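# Which $p$-adic Lie towers are perfectoid?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $p$-adic Lie torsor over a smooth affinoid is affinoid perfectoid whenever its geometric Sen map is surjective. This is the remaining implication in a conjecture of Rodríguez Camargo. We then show that the limit of a $p$-adic Lie tower, possibly ramified and over a possibly singular base, is a perfectoid space if and only if it contains no analytic disc. As a consequence, all Shimura varieties, their minimal and toroidal compactifications, and all local Shimura varieties are perfectoid at infinite level, for every prime $p$.

## 1. Introduction

Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$. All rigid spaces are over $C$, and $\mathbb D$ is the closed unit disc. Bellovin, Cai and Howe [BCH] ask which profinite étale covers $\widetilde X=(X_n)$ of a rigid space $X$ are perfectoid.

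The question has two meanings. If $X$ is a reduced affinoid, the cover is *affinoid perfectoid* when the completion of $\bigcup\mathcal O(X_n)$ for the supremum norm is a perfectoid algebra. A cover is *perfectoid* when this holds locally [S13, Definition 4.3]. A strictly weaker condition is that the diamond $\widetilde X^\diamond=\varprojlim X_n^\diamond$ is a perfectoid space.

Suppose that $X$ is smooth and that $\widetilde X$ is a torsor under a compact $p$-adic Lie group $G$ with Lie algebra $\mathfrak g$. Pan [Pan] and Rodríguez Camargo [RC1] constructed the *geometric Sen map*
$$\theta:\mathfrak g^\vee\otimes\widehat{\mathcal O}_{\widetilde X}\longrightarrow\Omega^1_X\otimes\widehat{\mathcal O}_{\widetilde X}.$$
We trivialize Tate twists throughout. Rodríguez Camargo conjectured that $\widetilde X$ is perfectoid if and only if $\theta$ is surjective [RC1, Conjecture 3.3.5].

### Previous results

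* The conjecture holds for abelian varieties, and for the covers of semi-abelian varieties and $p$-divisible rigid groups that come from the Tate module [BCH].
* For algebraic varieties defined over a discretely valued field, He [He] proved that surjectivity implies perfectoidness of the completed Riemann–Zariski stalks.
* Qiu and Yu [QY] disproved the "only if" direction. They conjectured that a perfectoid torsor has generically surjective Sen map, and proved this for curves.
* Shimura varieties are perfectoid at infinite level in the Hodge type [S15], abelian type [Sh] and pre-abelian type [HJ] cases. Partofard [Par] treats proper Shimura varieties with limpid integral models, hence all proper ones for large $p$. Rapoport–Zink spaces are treated in [SW].

### New results

**Theorem A.** *Let $X$ be a smooth affinoid and $\widetilde X\to X$ a torsor under a compact $p$-adic Lie group. If its geometric Sen map is surjective, then $\widetilde X$ is affinoid perfectoid. In particular, over any smooth rigid space, a torsor with surjective Sen map is perfectoid.*

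For the diamond we obtain a necessary and sufficient condition, and we can allow ramification. Call a sequence of finite morphisms $X=X_0\leftarrow X_1\leftarrow\cdots$ a *Lie tower* if there is a chain of closed analytic subsets $X=X^0\supset\dots\supset X^s=\emptyset$ with the following property. For each *stratum* $Y$, meaning a connected component of some $X^i\setminus X^{i+1}$ with its reduced structure, the maps $(X_n\times_XY)_{\rm red}\to Y$ form a profinite étale cover on which some compact $p$-adic Lie group acts, transitively on geometric fibres. Every $p$-adic Lie torsor is a Lie tower.

**Theorem B.** *For a Lie tower $\widetilde X$ over any rigid space $X$, the following are equivalent.*

1. *$\widetilde X^\diamond$ is a perfectoid space.*
2. *The preimage in $\widetilde X^\diamond$ of every affinoid open of $X$ is an affinoid perfectoid space.*
3. *No nonconstant map $\mathbb D\to X$ lifts compatibly to all the $X_n$.*

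*For a torsor, they are also equivalent to:*

4. *The pullback of $\widetilde X$ along every nonconstant map $\mathbb D\to X$ has nonzero Sen map.*

*For a torsor over a smooth $X$, they imply that $\theta$ is surjective on a dense Zariski open subset.*

The last assertion proves [QY, Conjecture 1.2] in all dimensions.

**Theorem C.** *Let $p$ be any prime and take $C=\mathbb C_p$.*

1. *For every Shimura datum and neat level $K^pK_p$, the cover $(\mathrm{Sh}_{K^pK'_p})_{K'_p\subset K_p}$ is affinoid perfectoid over every affinoid open of $\mathrm{Sh}_{K^pK_p}$. The same holds for the tower of every local Shimura variety.*
2. *The limit $\varprojlim_{K_p'}(\mathrm{Sh}^*_{K^pK'_p})^\diamond$ of the minimal compactifications is a perfectoid space. So is the limit of the toroidal compactifications, for a fixed cone decomposition that is smooth and projective with strict normal crossings boundary at level $K^pK_p$. In both cases, affinoid opens at finite level have affinoid perfectoid preimages.*

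For the compactifications we claim only the statement about diamonds.

### Method

After a finite étale cover, any differential form can be approximated by a form $d\log T$. This lets us choose coordinates whose Kummer tower, with group $\Gamma=\mathbb Z_p^d$, has almost the same Sen map as $\widetilde X$. On suitable finite levels of the product of the two towers, the elements of order $p$ in a finite quotient of $\Gamma$ then act like elements of $G$.

Almost purity, together with a ramification estimate at the finitely many Shilov points of $X$, gives a function of trace one and norm close to one for this elementary abelian group. A short algebraic lemma gives such a function for the whole finite quotient of $\Gamma$. Averaging with it descends approximate $p$-th roots to $\widetilde X$.

The ramification estimate follows the tradition of Tate and Sen. Testing at Shilov points is in the spirit of He's purity argument [BCH, Appendix B], but we need no integral model.

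## 2. Preliminaries

We normalize $|p|=p^{-1}$ and give reduced affinoid algebras their supremum norms. A reduced affinoid $X$ has a finite Shilov boundary $\Sigma$. For $x\in\Sigma$ there is $h\in\mathcal O(X)$ with $|h(x)|=1$ and $|h|<1$ on $\Sigma\setminus\{x\}$ [Ber, §2.4]. A function on a finite étale cover of $X$ attains its norm above $\Sigma$, as one sees from its characteristic polynomial.

### Perfectoid covers

We will use the following criterion.

**(P)** *A uniform Banach $C$-algebra $B$, with its spectral norm, is perfectoid if there is $\lambda<1$ such that every $b\in B^\circ$ is within $\lambda$ of a $p$-th power.*

Indeed, choose $\varpi\in C$ with $\lambda\le|\varpi|^p<1$. Iterating gives $b=\sum\varpi^{pi}b_i^p\equiv(\sum\varpi^ib_i)^p \pmod p$ with $b_i\in B^\circ$.

**Lemma 2.1.** *Consider profinite étale covers of reduced affinoids.*

(a) *A profinite étale cover of an affinoid perfectoid cover is affinoid perfectoid.*

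(b) *If $(X_n)$ is affinoid perfectoid and a cover $(X'_n)$ has compatible closed immersions $X'_n\to X_n$, then $(X'_n)$ is affinoid perfectoid.*

(c) *If $X'\to X$ is finite étale and surjective and $\widetilde X\times_XX'$ is affinoid perfectoid, then so is $\widetilde X$.*

*Proof.* Part (a) is contained in [S13, Lemmas 4.5 and 4.6].

For (b), the set $\varprojlim|X'_n|$ is Zariski closed in the affinoid perfectoid space attached to $(X_n)$. By [S15, Lemma 2.2.2] it underlies an affinoid perfectoid space, in whose algebra $\bigcup\mathcal O(X_n)$ has dense image. This algebra is therefore the completion of $\bigcup\mathcal O(X'_n)$ for the supremum norm.

Part (c) follows from a result of Kedlaya and Liu [KL, §3.3], but the proof is short. We may assume that $X'/X$ is Galois with group $H$ of order $p^au$, where $p\nmid u$. The completed algebras satisfy $B=B'^H$. Given $b\in B^\circ$, choose $f\in B'^\circ$ with $f^{p^{a+1}}\equiv b\pmod p$. Then $|hf-f|\le\lambda:=p^{-1/p^{a+1}}$ for $h\in H$. Divide the $p^a$-th elementary symmetric function of the $hf$ by the $p$-adic unit $\binom{p^au}{p^a}$. The result $b'\in B$ satisfies $|b'-f^{p^a}|\le\lambda$, so $|b'^p-b|\le\lambda$. Apply (P). ∎

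Let $\mathbb T^d=\operatorname{Spa}C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$. The *Kummer tower* of a map $T:X\to\mathbb T^d$ is the torsor under $\Gamma=\mathbb Z_p^d$ obtained by adjoining all $p$-power roots of the $T_i$. A *chart* is an étale map $T:X\to\mathbb T^d$.

Locally on $X$, a chart is a composite of rational embeddings and finite étale maps [Hub, Lemma 2.2.8]. For such a composite, the Kummer tower is affinoid perfectoid with algebra $\mathcal O(X)\widehat\otimes_{\mathcal O(\mathbb T^d)}C\langle T^{\pm1/p^\infty}\rangle$ [S13, Lemma 4.5]. Using a finite open cover, we obtain:

**(T)** *For any chart on an affinoid $X$, the constant-coefficient maps $\mathcal O(X)[T^{1/p^j}]\to\mathcal O(X)$ are bounded uniformly in $j$.*

For a smooth connected affinoid $X$, let $\overline X$ be its universal profinite étale cover. It dominates a component of the Kummer tower of a closed embedding of $X$ into a small polydisc in a torus. By Lemma 2.1 it is affinoid perfectoid. Thus functions on finite étale covers are dense in $\widehat{\mathcal O}(\overline X)$.

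### Sen theory

We use two properties of $\theta$, from [RC1, Theorems 3.3.2 and 3.3.4] and the local construction in [RC1, §3.2]. See also the summary in [QY, §2.2].

**(S1)** The map $\theta$ is compatible with pullback along maps of smooth rigid spaces and with homomorphisms of Lie groups. For the Kummer tower of $u:X\to\mathbb T^1$, it sends the standard linear form to $d\log u$.

**(S2)** Suppose that $G\subset\mathrm{GL}_n(\mathbb Q_p)$ and that $T$ is a chart on $X$. Define $\Theta_i\in\mathfrak g\otimes\widehat{\mathcal O}(\widetilde X)$ by
$$\theta(x)=\sum_{i=1}^d x(\Theta_i)\,d\log T_i\qquad(x\in\mathfrak g^\vee).$$
Every point of $X$ has a connected affinoid neighbourhood $U$ with the following property. Fix maps from $\overline U$ to $\widetilde X$ and to the Kummer tower, with monodromy $(\rho,c):\pi_1(U)\to G\times\Gamma$. There is $P\in\mathrm{GL}_n(\widehat{\mathcal O}(\overline U))$ such that the matrices $P^{-1}\Theta_iP$ are defined on a finite étale cover of $U$, and
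$$\rho(\sigma)\,\sigma(P)=\exp\Big(\sum_ic_i(\sigma)\Theta_i\Big)P\tag{1}$$
whenever $(\rho(\sigma),c(\sigma))$ is close enough to the identity.

Property (S2) is the construction of $\theta$ written in a basis. The columns of $P$ are a basis of the Sen module of $\mathbb Q_p^n$, and the $\Theta_i$ give the action of $\operatorname{Lie}\Gamma$ on it. By Ado's theorem, some open subgroup of any $G$ embeds in a $\mathrm{GL}_n(\mathbb Q_p)$.

## 3. Trace estimates

Let a finite group $H$ act isometrically on a nonzero commutative non-archimedean Banach $C$-algebra $R$. Put $\operatorname{tr}_H=\sum_{h\in H}h$ and
$$\tau(R,H)=\log_p\inf\{|e|:\operatorname{tr}_He=1\}\ \ge0 .$$
Summing over coset representatives shows that $\tau(R,H')\le\tau(R,H)$ for $H'\subset H$. The next lemma is a partial converse. It is a quantitative relative of Chouinard's theorem; compare the norm-one formulas of [AK].

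**Lemma 3.1.** *Let $H=\langle\gamma\rangle\times J$, where $\gamma$ has order $p^{m+1}$. Put $\sigma=\gamma^{p^m}$ and $H'=\langle\sigma\rangle\times J$. If $\tau(R,H')<1/2$, then $\tau(R,H)\le2\tau(R,H')$.*

*Proof.* Let $\operatorname{tr}_{H'}e=1$ and $|e|=p^\epsilon$ with $\epsilon<1/2$. Put $e_0=\operatorname{tr}_Je$. The element
$$w=-\sum_{i=0}^{p-1}i\,\sigma^ie_0\quad\text{satisfies}\quad|w|\le p^\epsilon,\qquad\sigma w-w=1-pe_0.\tag{2}$$
So $u=\gamma w-w$ is $J$-invariant, with $|u|\le p^\epsilon$ and $|\sigma u-u|\le p^{\epsilon-1}$. Hence $|\operatorname{tr}_{H'}(eu)-u|\le p^{2\epsilon-1}$. Since $\sum_{i<p^m}\gamma^iu=\sigma w-w$, we get $|\operatorname{tr}_H(eu)-1|<1$. Thus $eu/\operatorname{tr}_H(eu)$ has trace one and norm at most $p^{2\epsilon}$. ∎

For the rest of this section, $F$ is a complete valued field containing $C$, and $\mathbb F$ is its completed algebraic closure. For a finite extension $L/F$ put
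$$\tau(L/F)=\log_p\inf\{|e|:\operatorname{tr}_{L/F}e=1\}=-\log_p\|\operatorname{tr}_{L/F}\|.$$
This is Hyodo's *depth* of ramification [Hy]. It lies between $0$ and $\log_p[L:F]$. It is additive in towers, since the two formulas give the two inequalities.

We also use the Ax–Sen inequality [Ax]. If $w\in\mathbb F$ and $|\sigma w-w|\le\epsilon$ for all $\sigma\in\mathrm{Gal}_F$, where $\epsilon>0$, then $w$ is within $p^2\epsilon$ of an element of $F$.

**Lemma 3.2.** *Let $\chi:\mathrm{Gal}_F\to\mathbb Z/p^k$ be a continuous homomorphism. Suppose that some $w\in\mathbb F$ satisfies $\sigma w-w\equiv\chi(\sigma)\pmod{p^k\mathcal O_{\mathbb F}}$ for all $\sigma$. Then the extension cut out by $\chi\bmod p$ has depth at most $2^{6-k}$.*

*Proof.* We may assume that $\chi$ is surjective, and choose $\gamma$ with $\chi(\gamma)=1$. Let $L_j$ be cut out by $\chi\bmod p^j$, and put $\tau_j=\tau(L_j/F)$.

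By Ax–Sen there is $a\in L_k$ with $|w-a|\le p^{2-k}$. The element $p^{-k}(1+a-\gamma a)$ has trace one and absolute value at most $p^2$. So $\tau_k\le2$.

For $1\le j<k$ we have $\tau(L_{j+1}/L_j)=\tau_{j+1}-\tau_j$. This is at least $1/2$ for at most four values of $j$. For the other values, Lemma 3.1 gives $\tau_{j+1}\le2(\tau_{j+1}-\tau_j)$, that is, $\tau_{j+1}\ge2\tau_j$. Hence $2^{k-5}\tau_1\le2$. ∎

Let $t=(t_1,\dots,t_d)$ be elements of $F$ of absolute value one. Choose compatible roots and put $F^{(j)}=F(t^{1/p^j})$. Give the algebra $F[Z_1,\dots,Z_d]/(Z_i^{p^j}-t_i)$ its spectral norm. Its constant-coefficient map is $p^{-dj}\operatorname{tr}$, which has norm $p^{dj-\tau(F^{(j)}/F)}$. Define
$$\nu(F,t)=\sup_j\big(dj-\tau(F^{(j)}/F)\big)=\sum_{j\ge0}s_j,\qquad s_j=d-\tau(F^{(j+1)}/F^{(j)})\ge0.$$
So $p^{\nu(F,t)}$ is the best common bound for these maps.

**Lemma 3.3.** (a) *For $L/F$ finite, $\nu(L,t)\le\nu(F,t)+\tau(L/F)$.*

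(b) *We have $\nu(F^{(1)},t^{1/p})\le\max\big(\nu(F,t)-\tfrac1{p+1},\ \tfrac12\nu(F,t)\big)$.*

*Proof.* Part (a) follows from $\tau(L^{(j)}/L)+\tau(L/F)\ge\tau(F^{(j)}/F)$.

The left side of (b) is $\sum_{j\ge1}s_j$, so we may assume that $s:=s_0<1/(p+1)$. It suffices to prove $s_1\le s/p$, since then $s_{j+1}\le s_j/p$ for all $j$ by induction.

As $s<1$, we have $[F^{(1)}:F]=p^d$. Below, $a$ runs over $\{0,\dots,p-1\}^d$. Every $z\in F^{(1)}$ can be written uniquely as $\sum z_at^{a/p}$ with $z_a\in F$, and $|z_a|\le p^s|z|$. It follows that $z^p$ is within $p^{ps-1}|z|^p$ of the element $\sum z_a^pt^a$ of $F$.

Let $f=\sum f_aZ^a\in F^{(1)}[Z]/(Z_i^p-t_i^{1/p})$ be nonzero, and put $M=\max|f_a|$. By the preceding estimate, $f^p$ is within $p^{ps-1}M^p$ of an element $\sum g_at^{a/p}$ with $g_a\in F$ and $\max|g_a|=M^p$. That element has absolute value at least $p^{-s}M^p>p^{ps-1}M^p$. So $|f|^p\ge p^{-s}M^p$, which proves $s_1\le s/p$. ∎

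### Two families of subgroups

Let $G\subset\mathrm{GL}_n(\mathbb Q_p)$ be compact of dimension $r$, and let $\Gamma=\mathbb Z_p^d$ with $0\le d\le r$. Fix a basis $x_1,\dots,x_r$ of $\mathfrak g^\vee$, with dual lattice $\Lambda\subset\mathfrak g$. For large $m$, the set $G_m=\exp(p^m\Lambda)$ is an open subgroup of $G$. Put $\Pi_m=G_m\times p^m\Gamma$, and define $\chi_{m,j}:\Pi_m\to\mathbb Z_p$ by
$$\chi_{m,j}(g,\gamma)=p^{-m}\big(\gamma_j-x_j(\log g)\big),\qquad1\le j\le r,$$
where $\gamma_j=0$ for $j>d$.

By the Campbell–Hausdorff formula, $\chi_{m,j}$ is a homomorphism modulo $p^k$ once $m-k$ exceeds a constant. Let $\Pi'_m\subset\Pi_m$ be the common kernel of the $\chi_{m,j}$ modulo $p$. Then
$$\Pi'_m\cap(G\times p^{m+1}\Gamma)=\Pi_{m+1},\qquad\Pi'_m\cap\Gamma=p^{m+1}\Gamma.\tag{3}$$
Call $G$ *small* if its adjoint action preserves $\Lambda$ and is trivial on $\Lambda/p\Lambda$. This holds for some open subgroup. If $G$ is small, then $\Pi_m$ and $\Pi'_m$ are normal in $G\times\Gamma$.

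**Lemma 3.4.** *Let $(\rho,c):\mathrm{Gal}_F\to G\times\Gamma$ be a continuous homomorphism. Suppose that $\Theta_1,\dots,\Theta_d\in\mathfrak g\otimes\mathbb F$ and $P\in\mathrm{GL}_n(\mathbb F)$ satisfy (1) whenever $(\rho(\sigma),c(\sigma))$ is close to the identity. Let $F_m\subset F'_m$ be the fixed fields of the preimages of $\Pi_m$ and $\Pi'_m$.*

*There is a constant $m_1$ with the following property. If $k\ge1$, $m\ge m_1+k$, and*
$$|x_j(\Theta_i)-\delta_{ij}|\le p^{-k}\qquad(1\le i\le d,\ 1\le j\le r),\tag{4}$$
*then $F'_m/F_m$ is a tower of at most $r$ cyclic extensions of degree $p$, each of depth at most $2^{6-k}$.*

*Proof.* Write $O(p^a)$ for a matrix with entries in $p^{a-b}\mathcal O_{\mathbb F}$, where $b$ is independent of $m$, $k$ and $\sigma$. For large $m$ and $\sigma\in\mathrm{Gal}_{F_m}$, equation (1) gives
$$\sigma(P)P^{-1}=1+Y(\sigma)+O(p^{2m}),\qquad Y(\sigma)=\sum_ic_i(\sigma)\Theta_i-\log\rho(\sigma)=O(p^m).$$
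By Ax–Sen there is a matrix $P_m$ over $F_m$ with $P-P_m=O(p^m)$. For large $m$ it is invertible, and $Q=PP_m^{-1}=1+O(p^m)$. Then
$$\sigma Q-Q=(\sigma(P)P^{-1}-1)Q=Y(\sigma)+O(p^{2m}).$$

Extend $x_j$ linearly to all matrices and put $w_j=p^{-m}x_j(Q)$. By (4), once $m-k$ exceeds a constant,
$$\sigma w_j-w_j\equiv\chi_{m,j}(\rho(\sigma),c(\sigma))\pmod{p^k\mathcal O_{\mathbb F}}.$$
This congruence persists over finite extensions of $F_m$. Apply Lemma 3.2 successively for $j=1,\dots,r$. ∎

## 4. Comparison with a Kummer tower

**Proposition 4.1.** *Let $X$ be an affinoid with a chart $T:X\to\mathbb T^d$, $d\ge1$, whose Kummer tower is affinoid perfectoid. Let $\widetilde X\to X$ be a $G$-torsor with $\dim G=r$, and let $k\ge1$ satisfy $2^k\ge2^{d+8}pr$. Suppose that there are $x_1,\dots,x_d\in\mathfrak g^\vee$ with*
$$\theta(x_j)=d\log T_j+\sum_ia_{ij}\,d\log T_i,\qquad|a_{ij}|\le p^{-k}\ \text{ on }\widetilde X.$$
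*Then $\widetilde X$ is affinoid perfectoid.*

The essential point is that $k$ does not depend on $X$ or on $T$.

*Proof.* The forms $x_1,\dots,x_d$ are linearly independent. Complete them to a basis of $\mathfrak g^\vee$. After multiplying the new basis vectors by a power of $p$, condition (4) holds at every point of $\widetilde X$.

Replace $G$ by an open subgroup and $X$ by the corresponding finite étale cover. We may then assume that $G$ is a small subgroup of $\mathrm{GL}_n(\mathbb Q_p)$. Let $\widetilde Y$ be the fibre product of $\widetilde X$ and the Kummer tower. It is a $(G\times\Gamma)$-torsor, and it is affinoid perfectoid by Lemma 2.1(a). Put
$$X_m=\widetilde X/G_m,\qquad Y_m=\widetilde Y/\Pi_m,\qquad Y'_m=\widetilde Y/\Pi'_m,\qquad\eta=r2^{6-k}\le\frac{2^{-d}}{4p}.$$
The roots $t_m=T^{1/p^m}$ are functions on $Y_m$.

**Step 1.** *For large $m$ and all $j$, the constant-coefficient map $\mathcal O(Y'_m)[t_m^{1/p^j}]\to\mathcal O(Y'_m)$ has norm at most $p^{3\eta}$.*

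Let $x$ be a Shilov point of $X$, with completed residue field $F$. We first check that $\nu(F,T)<\infty$. Choose $h$ with $|h(x)|=1$ and $|h|<1$ at the other Shilov points. For $f\in\mathcal O(X)[T^{1/p^j}]$, apply (T) to $h^Nf$ and let $N\to\infty$. This shows that the bound in (T) holds for the image of $f$ in the fibre over $x$. By homogeneity and density, it holds for the whole fibre algebra.

Evaluating (S2) at a geometric point over $x$ puts us in the situation of Lemma 3.4. Put $\nu_m=\nu(F'_m,t_m)$, which is finite by Lemma 3.3. By (3) we have $F_{m+1}=F'_m(t_m^{1/p})$. By Lemma 3.4 we have $\tau(F'_{m+1}/F_{m+1})\le\eta$ for large $m$. So Lemma 3.3 gives
$$\nu_{m+1}\le\max\Big(\nu_m-\frac1{p+1},\ \frac{\nu_m}2\Big)+\eta.$$
Since $\eta<1/(p+1)$, it follows that $\limsup\nu_m\le2\eta$.

There are finitely many Shilov points, so for large $m$ we have $\nu_m\le3\eta$ for all of them. The cover $Y'_m\to X$ is Galois, and its automorphisms multiply the entries of $t_m$ by roots of unity. Hence the same bound holds at every point of $Y'_m$ above the Shilov boundary. These points compute the norm of $\mathcal O(Y'_m)$, which proves Step 1.

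**Step 2.** *For large $m$, we have $\tau(\mathcal O(Y'_m),E)\le3\eta$, where $E=\Pi_m/\Pi'_m$.*

Let $R$ and $R'$ be the completions of $\bigcup_j\mathcal O(Y_m)[t_m^{1/p^j}]$ and $\bigcup_j\mathcal O(Y'_m)[t_m^{1/p^j}]$. Both are finite étale over the perfectoid algebra of the Kummer tower. The extension $R'/R$ is Galois with group $E$, which fixes the adjoined roots.

By almost purity [S12, Theorem 7.9], the trace $R'^\circ\to R^\circ$ is almost surjective. Thus $\tau(R',E)=0$. By Step 1, the constant coefficient extends to an $E$-equivariant map $R'\to\mathcal O(Y'_m)$ of norm at most $p^{3\eta}$. It sends $1$ to $1$, so it preserves the property of having trace one. This proves Step 2.

**Step 3.** *There is $\epsilon<1/p$ such that, for all large $m$, some $e_m\in\mathcal O(Y_m)$ has $|e_m|\le p^\epsilon$ and $\operatorname{tr}_{\Gamma/p^m\Gamma}e_m=1$.*

By (3), the group $\Gamma/p^{m+1}\Gamma$ acts on $Y'_m$, and its subgroup $p^m\Gamma/p^{m+1}\Gamma$ acts as a subgroup of $E$. So $\tau\le3\eta$ for this subgroup. Apply Lemma 3.1 once for each of the $d$ cyclic factors. We get
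$$\tau\big(\mathcal O(Y'_m),\Gamma/p^{m+1}\Gamma\big)\le3\cdot2^d\eta\le\frac3{4p}.$$
Since $\mathcal O(Y'_m)\subset\mathcal O(Y_{m+1})$, we can take $\epsilon=7/(8p)$.

**Step 4.** Let $b\in\bigcup_m\mathcal O(X_m)^\circ$. Since $\widetilde Y$ is affinoid perfectoid, for large $m$ there is $f\in\mathcal O(Y_m)^\circ$ with $f^p\equiv b\pmod p$. As $b$ is $\Gamma$-invariant, $|\gamma f-f|\le p^{-1/p}$ for all $\gamma\in\Gamma$.

The element $b'=\operatorname{tr}_{\Gamma/p^m\Gamma}(e_mf)$ lies in $\mathcal O(X_m)$, and
$$|b'-f|=\Big|\sum_\gamma\gamma(e_m)(\gamma f-f)\Big|\le\lambda:=p^{\epsilon-1/p}<1.$$
Hence $|b'^p-b|\le\lambda$. By (P), the completion of $\bigcup\mathcal O(X_m)$ is perfectoid. ∎

## 5. Proof of Theorem A

The hypothesis on the Kummer tower in Proposition 4.1 is in fact automatic.

**Lemma 5.1.** *The Kummer tower of any chart $T$ on an affinoid $X$ is affinoid perfectoid.*

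*Proof.* Write $\mathcal O(X)=\mathcal O(\mathbb T^d)\langle Z_1,\dots,Z_s\rangle/(f_1,\dots,f_s)$ with invertible Jacobian [Hub, Proposition 1.7.1]. Let $W\subset\mathbb T^d\times\mathbb D^s$ be the locus where all $|f_j|\le p^{-a}$. For large $a$, Newton's method gives a retraction $q:W\to X$ over $\mathbb T^d$. Fix such an $a$.

Put $U_j=1+p^NZ_j$. The map $(T,U)$ identifies $W$ with a rational subset of $\mathbb T^{d+s}$, so its Kummer tower is affinoid perfectoid. Put $U'_j=U_j/q^*(U_j|_X)$. Then
$$d\log U'_j-d\log U_j=-q^*d\log(U_j|_X).$$
The right side is a combination of the $d\log T_i$ whose coefficients tend to zero as $N\to\infty$.

By (S1) and Proposition 4.1, the Kummer tower of $(T,U')$ over $W$ is affinoid perfectoid for large $N$. Restrict it to $X$ and set all roots of the $U'_j$ equal to $1$. This gives the Kummer tower of $T$, so Lemma 2.1(b) applies. ∎

**Lemma 5.2.** *Let $X=\operatorname{Spa}A$ be smooth and connected, and put $S=\widehat{\mathcal O}(\overline X)$. Consider functions $T$ on finite étale covers of $X$ with $|T-1|<1$. The forms $d\log T$ are dense in $\Omega^1_A\otimes_AS$.*

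*Proof.* It suffices to approximate a finite sum $\omega=\sum a_i\,db_i$, with $b_i\in A^\circ$ and $a_i$ defined on a finite étale cover. We use equations familiar from work of Fontaine and Colmez:
$$v_i^{p^{2N}}+p^Nv_i=b_i .$$
Their roots satisfy $|v_i|\le1$, and the derivative $p^N(1+p^Nv_i^{p^{2N}-1})$ is a unit. So they can be solved on a finite étale cover. For $T=1+p^N\sum a_iv_i$ we have
$$dT=\sum_i\frac{a_i\,db_i}{1+p^Nv_i^{p^{2N}-1}}+p^N\sum_iv_i\,da_i.$$
As $N\to\infty$, we get $T\to1$ and $dT\to\omega$. ∎

*Proof of Theorem A.* We may assume that $X=\operatorname{Spa}A$ is connected of dimension $d\ge1$. Put $S=\widehat{\mathcal O}(\overline X)$ and fix a map $\overline X\to\widetilde X$.

We will use the following reduction twice. Let $X'\to X$ be a finite level of $\overline X$, and let $\widetilde X'$ be the image of $\overline X$ in $\widetilde X\times_XX'$. This is a torsor under a closed subgroup of $G$, and $\widetilde X\times_XX'$ is its product with a profinite set. By (S1) and Lemma 2.1(a),(c), we may replace $\widetilde X\to X$ by $\widetilde X'\to X'$. Pointwise conditions on the new torsor can be checked on $\overline X$.

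*Case 1: there are $x_1,\dots,x_d\in\mathfrak g^\vee$ such that the $\theta(x_j)$ form a basis.* Fix $k$ as in Proposition 4.1. By Lemma 5.2 there are functions $T_j$ on a finite level $X'$, with $|T_j-1|<1$, such that
$$d\log T_j\in\theta(x_j)+p^k\sum_iS^\circ\,\theta(x_i).$$
The $d\log T_j$ form a basis, so $T$ is a chart on $X'$. Inverting the change of basis gives the estimate required in Proposition 4.1. That proposition and Lemma 5.1 show that $\widetilde X'$ is affinoid perfectoid.

*Case 2: the general case.* Choose a basis $x_1,\dots,x_r$ of $\mathfrak g^\vee$. The surjection $\theta:S^r\to\Omega^1_A\otimes S$ has a section. Approximate this section at a finite level and make the reduction above. We obtain a map $s:\Omega^1_A\to A^r$ such that $\theta\circ s$ is invertible.

The module $K=\operatorname{coker}s$ is projective of rank $r-d$. Let $\ell_1,\dots,\ell_r\in K$ be the images of the standard basis. Then the pairs $(\theta(x_j),\ell_j)$ form a basis of $(\Omega^1_A\oplus K)\otimes S$.

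Let $V\to X$ be the vector bundle whose module of linear functions is $K$. For $a\ge1$, let $V_a\subset V$ be the locus where all $|\ell_j|\le p^{-a}$. It is a smooth affinoid of dimension $r$. Over $V_a$, form the product of the pullback of $\widetilde X$ and the Kummer tower of $(1+\ell_j)_j$. This is a $(G\times\mathbb Z_p^r)$-torsor. If $y_j$ is the $j$-th coordinate of $\mathbb Z_p^r$, its Sen map sends $x_j+y_j$ to
$$\theta(x_j)+d\log(1+\ell_j).$$
These $r$ forms are a basis along the zero section. Being a basis is an open condition, so by quasi-compactness they are a basis over $V_a$ for large $a$.

By Case 1, this torsor is affinoid perfectoid. Setting all roots of the $1+\ell_j$ equal to $1$ recovers $\widetilde X$. Apply Lemma 2.1(b). ∎

## 6. Proof of Theorem B

### Discs

**Lemma 6.1.** *A $p$-adic Lie torsor over $\mathbb D$ with zero Sen map has a section over a smaller disc about $0$.*

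*Proof.* We begin with an estimate for derivations. Let $L/F$ be a cyclic extension of degree $p$ of complete fields over $C$, with $\tau(L/F)<1$. Let $\partial$ be a bounded derivation of $F$. We claim that its extension to $L$ satisfies
$$\|\partial\|_L\le p^{2p\,\tau(L/F)}\|\partial\|_F.\tag{5}$$

Take $\beta$ with $p^{\tau(L/F)}<\beta<p$. By (2) there is $w\in L$ with $|w|\le\beta$ whose conjugates are at mutual distance one. Its minimal polynomial $\Phi$ satisfies $|\Phi'(w)|=1$ and $\|\Phi\|_\beta\le\beta^p$, where $\|\cdot\|_\beta$ is the Gauss norm of radius $\beta$. By Lagrange interpolation, any $f\in L$ equals $Q(w)$ for a polynomial $Q$ over $F$ with $\|Q\|_\beta\le\beta^{p-1}|f|$. Writing a superscript $\partial$ for differentiation of coefficients, we have
$$\partial f=Q^\partial(w)-Q'(w)\,\Phi^\partial(w)/\Phi'(w).$$
So $|\partial f|\le\beta^{2p}\|\partial\|_F|f|$, which proves (5).

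Any finite étale cover splits near $0$. After shrinking the disc, we may therefore assume that $G$ is a small subgroup of $\mathrm{GL}_n(\mathbb Q_p)$. Let $\mathbb D_m$ be the cover attached to $G_m$, let $z$ be the coordinate on $\mathbb D$, and put $\partial=d/dz$.

Apply (S2) with the chart $1+pz$ at the Gauss point. Over a finite extension $F$ of its completed residue field, we get $\rho(\sigma)\sigma(P)=P$ for all $\sigma\in\mathrm{Gal}_F$. Now apply Lemma 3.4 with $d=0$ and $k=m-m_1$. Here $F'_m=F_{m+1}$, so $F_{m+1}/F_m$ is a tower of at most $r$ cyclic extensions of degree $p$, each of depth at most $2^{6+m_1-m}$.

These depths are summable. By (5), the norm of $\partial$ on $F_m$ is bounded by a constant $M$ independent of $m$. Every residue field of $\mathbb D_m$ above the Gauss point embeds in $F_m$, so $\|\partial\|\le M$ on $\mathcal O(\mathbb D_m)$.

Choose compatible points $z_m\in\mathbb D_m(C)$ above $0$. The Taylor series $\sum_i(\partial^if)(z_m)z^i/i!$, for $f\in\mathcal O(\mathbb D_m)$, converge on any disc of radius less than $M^{-1}p^{-1/(p-1)}$. They define compatible sections of all the $\mathbb D_m$ over such a disc. ∎

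**Lemma 6.2.** *Let $\widetilde X$ be a $p$-adic Lie torsor over a smooth connected $X$. The locus $Z\subset X$ where $\theta$ is not surjective is a closed analytic subset. If $Z=X$, then some nonconstant map $\mathbb D\to X$ lifts to $\widetilde X$.*

*Proof.* Both claims can be checked locally and on a finite étale cover. By (S2) we may assume that $X$ is affinoid with a chart and that the matrices $\theta_i=P^{-1}\Theta_iP$ have entries in $\mathcal O(X)$. Then $Z$ is the locus where the $\theta_i$ are linearly dependent, which is closed analytic.

If $Z=X$, there is a nontrivial relation $\sum v_i\theta_i=0$ with $v_i\in\mathcal O(X)$. Choose a $C$-point $x$ where the vector field $v=\sum v_iT_i\partial_{T_i}$ is nonzero. As $v$ is a bounded operator, the formula $f\mapsto\sum_j(v^jf)(x)z^j/j!$ defines an integral curve on a small disc. By (S1), the pullback of $\widetilde X$ to this disc has zero Sen map. Apply Lemma 6.1. ∎

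### Gluing along a hypersurface

**Lemma 6.3.** *Let $(X_n)$ be a tower of finite morphisms over an affinoid $X$, and let $g\in\mathcal O(X)^\circ$. Put $W=\varprojlim X_n^\diamond$, and let $W[a,b]$ be the locus $a\le|g|\le b$. Suppose that $W[0,0]$ and all $W[\lambda,1]$, for $\lambda\in p^{-\mathbb N}$, are affinoid perfectoid spaces. Then so is $W$.*

*Proof.* We work in the v-topology, with $\mathcal F=\mathcal O^+/p$. On an affinoid perfectoid space $Y$, the sheaf $\mathcal F$ has almost zero higher cohomology, and its sections are almost $\mathcal O^+(Y)/p$ [S17, Proposition 8.8].

Choose a v-cover $Y^0\to W$ by an affinoid perfectoid space. The terms $Y^i$ of its Čech nerve are Zariski closed in products of copies of $Y^0$ over $C$, so they are affinoid perfectoid. They almost compute the cohomology of $\mathcal F$.

**Step 1.** *$H^1(W,\mathcal F)$ is almost zero.*

We have $\mathcal O^+(Y^i[0,0])/p=\varinjlim_\lambda\mathcal O^+(Y^i[0,\lambda])/p$. So $\varinjlim_\lambda H^1(W[0,\lambda],\mathcal F)$ is almost isomorphic to $H^1(W[0,0],\mathcal F)$, which is almost zero.

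Let $\alpha\in H^1(W,\mathcal F)$, and let $\pi\in C$ satisfy $0<|\pi|<1$. For some $\lambda$, the class $\pi\alpha$ vanishes on both $W[0,\lambda]$ and $W[\lambda,1]$. It is therefore the Mayer–Vietoris boundary of some $f\in\mathcal F(W[\lambda,\lambda])$.

Choose a power $q$ of $p$ with $\lambda^{1/q}>|\pi|$, and put $\mu=\lambda p^{-q}$. On the affinoid perfectoid space $W[\mu,1]$, the function $g$ is a unit. The approximation lemma [S12, Corollary 6.7] gives a unit $h$ there with $|h|^q=|g|/\lambda$ at every point. In particular $h$ is a unit of $\mathcal O^+$ on $W[\lambda,\lambda]$. Since $H^1(W[\mu,1],\mathcal F)$ is almost zero, we can write
$$\pi f/h=f_1+f_2,\qquad f_1\in\mathcal F(W[\mu,\lambda]),\quad f_2\in\mathcal F(W[\lambda,1]).$$

On $W[\mu,\lambda]$ we have $|h|\le1$, and on $W[\mu,\mu]$ we have $|h|=|p|$. So $hf_1$ extends by zero to $W[0,\lambda]$. On $W[\lambda,1]$ we have $|\pi h|\le1$. Hence $\pi^2f=\pi(hf_1)+(\pi h)f_2$ has zero boundary, and $\pi^3\alpha=0$.

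**Step 2.** *$B=\mathcal O(W)$ is perfectoid.*

The algebra $B$ is closed in $\mathcal O(Y^0)$, so it is a uniform Banach algebra. Let $K^\bullet=\mathcal O(Y^\bullet)^\circ$ be the Čech complex, and let $\varpi^p=p$. Frobenius identifies $K^\bullet/\varpi$ with $K^\bullet/p$. By Step 1, $H^1(K^\bullet/\varpi)$ is almost zero.

Fix $\pi$ with $|\varpi|<|\pi|<1$. For a cocycle $y\in K^1$ we can write $\pi y=du+\varpi y'$, where $y'$ is again a cocycle. Iterating and summing shows that $\pi$ kills $H^1(K^\bullet)$.

Given $b\in B^\circ$, choose $f\in K^0$ with $f^p\equiv b\pmod p$. Then $df=\varpi y$ for a cocycle $y\in K^1$. Write $\pi y=du$. The element $b'=f-(\varpi/\pi)u$ lies in $B$, and $|b'^p-b|\le|\varpi/\pi|$. Apply (P).

**Step 3.** Put $W'=\operatorname{Spa}(B,\mathcal O^+(W))$. There is a tautological map $i:W\to W'$, and the maps $\mathcal O(X_n)\to B$ give $j:W'\to W$. Maps into $W$ or $W'$ are determined by their effect on functions, so $ji=\mathrm{id}$. Thus $iji=i$. Since $i^*$ is the identity of $B$, we get $ij=\mathrm{id}$. ∎

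### Completion of the proof

Over a stratum $Y$, a Lie tower is the product of a connected $p$-adic Lie torsor and a profinite set. To see this, write a geometric fibre as $G/I$. The action of $\pi_1(Y)$ commutes with $G$, so it factors through a closed subgroup $H$ of $N_G(I)/I$. This Lie group acts freely on $G/I$, and the quotient map has a continuous section.

Clearly (2) implies (1).

For (1) ⇒ (3), we use the derivation argument of [BCH, Lemma 3.9]. After shrinking, a lifted disc maps into an affinoid perfectoid $\operatorname{Spa}(R,R^+)$ lying over an affinoid of $X$. This gives a map $R^\circ\to\mathcal O_C\langle z\rangle$. Every element of $R^\circ$ has the form $a^p+pb$. By induction, the derivative of its image is divisible by every power of $p$. So the map to $X$ is constant on a subdisc, and hence on $\mathbb D$.

We prove (3) ⇒ (2) for reduced affinoid $X$ by induction on dimension, starting with the empty space. The hypotheses pass to open and to closed subspaces.

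Choose $g\in\mathcal O(X)^\circ$, not identically zero on any irreducible component, such that $\{g\ne0\}$ is smooth and each of its connected components lies in a stratum. The induction hypothesis applies to $\{g=0\}$. By Lemma 6.3, it remains to treat the affinoids $\{|g|\ge\lambda\}$. So we may assume that $X$ is smooth and connected and that $\widetilde X$ is a torsor.

By Lemma 6.2 and (3), there is a nonzero $g'\in\mathcal O(X)^\circ$ vanishing on the degeneracy locus of $\theta$. The induction hypothesis applies to $\{g'=0\}$, and Theorem A applies to each $\{|g'|\ge\lambda\}$. Lemma 6.3 gives (2).

For torsors, (3) and (4) are equivalent by Lemma 6.1, since a trivial torsor has zero Sen map. Generic surjectivity follows from (3) and Lemma 6.2. ∎

## 7. Applications

We use two observations. A nonconstant disc in $X$ has a nonconstant subdisc lying in a single stratum. Also, by (S1), a disc that lifts to a torsor with surjective Sen map has zero differential, and so is constant.

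**Corollary 7.1.** *Let $X$ be smooth with a strict normal crossings divisor. Let $\widetilde X\to X$ be a pro-Kummer-étale torsor under a compact $p$-adic Lie group $G$, with surjective logarithmic Sen map. Then $\widetilde X$ satisfies conditions (1)–(3) of Theorem B.*

*Proof.* The reduced preimages of the strata of the divisor are étale over them, so $\widetilde X$ is a Lie tower. It suffices to show that the torsor attached to each stratum $Y$ has surjective Sen map.

Locally there is an étale map $T:X\to\mathbb D^e\times\mathbb T^{d-e}$ such that the divisor is $T_1\cdots T_e=0$ and $Y$ is $T_1=\dots=T_e=0$. The construction of [RC1] gives (S2) for this chart and the Kummer-étale fundamental group. The $\Theta_1,\dots,\Theta_d$ are linearly independent at every point.

Restrict equation (1) to $Y$. With the induced log structure, its fundamental group is $\widehat{\mathbb Z}^e\times\pi_1(Y)$, where the second factor fixes the roots of $T_1,\dots,T_e$. Put $I=\rho(\widehat{\mathbb Z}^e)$.

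The first factor acts trivially on functions on the reduced covers of $Y$. So (1) shows that $\Theta_1,\dots,\Theta_e$ span $\operatorname{Lie}I$. On the second factor, (1) says that $\Theta_{e+1},\dots,\Theta_d$ are the Sen operators of $\rho|_{\pi_1(Y)}$. They are linearly independent modulo $\operatorname{Lie}I\otimes\widehat{\mathcal O}$. The torsor attached to $Y$ has monodromy $\pi_1(Y)\to N_G(I)/I$, so its Sen map is surjective. ∎

*Proof of Theorem C.* The Sen map of the infinite-level torsor is surjective for every Shimura variety, and so is the logarithmic Sen map on a toroidal compactification as in the statement [RC2, Theorem 1.1.4 and §5]. It is also surjective for local Shimura varieties [DR]. In each case it is the pullback, under the Hodge–Tate period map, of the surjection from the dual of the Lie algebra onto the dual of the universal nilpotent radical. So part 1 follows from Theorem A, and the toroidal case follows from Corollary 7.1.

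For minimal compactifications, fix $\mathbb C\cong\mathbb C_p$. We recall their structure [BB], [Pink, Chapter 6]. For $K'_p$ open and normal in $K_p$, the transition map is the quotient by the finite group $K_p/K'_p$. A connected component at level $K^pK_p$ compactifies a quotient $\Delta\backslash\mathcal D$, with $\Delta\subset\mathbf G(\mathbb Q)$ neat and arithmetic. It is a finite union of strata $Y=\Delta_{\mathcal B}\backslash\mathcal B$, where $\mathcal B$ is $\mathcal D$ or a rational boundary component.

If $\mathcal B$ is not a point, its stabilizer $\mathbf P_{\mathcal B}$ has an adjoint $\mathbb Q$-quotient $\mathbf G_{\mathcal B}$ such that $\mathcal B$ is a component of a Shimura datum for $\mathbf G_{\mathcal B}$. The group $\Delta_{\mathcal B}$ is the image of $\Delta\cap\mathbf P_{\mathcal B}(\mathbb Q)$, and it is neat and arithmetic. Strata at deeper level are finite étale over strata. Thus the minimal compactifications form a Lie tower.

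A connected component of the tower over $Y$ has the form $(\Delta_{n,\mathcal B}\backslash\mathcal B)_n$, and all components are isomorphic over $Y$. The groups $\Delta_n$ shrink to $1$ in $\mathbf G(\mathbb Q_p)$, so the $\Delta_{n,\mathcal B}$ shrink to $1$ in $\mathbf G_{\mathcal B}(\mathbb Q_p)$. Hence this component dominates the Lie torsor over $Y$ with monodromy $\Delta_{\mathcal B}\to\mathbf G_{\mathcal B}(\mathbb Q_p)$.

The group $\Delta_{\mathcal B}$ is commensurable with a neat congruence subgroup. So, on a finite étale cover of $Y$, this monodromy representation is the étale pullback of the standard one on a Shimura variety for $\mathbf G_{\mathcal B}$. Its Sen map is therefore surjective by [RC2]. Thus no nonconstant disc lifts to the tower, and Theorem B applies. ∎

Finally, we return to two questions left open in [BCH].

* Theorem A and the computation of the Sen map in [BCH, Proposition 4.6] extend their classification [BCH, Theorem 1.4] from semi-abelian to all semi-abeloid varieties.
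* Their Conjecture 5.6 concerns abelian covers of varieties with globally generated $1$-forms. Its first assertion is perfectoidness over the locus where the Sen map is surjective, which follows from Theorem A. Its second assertion, that the diamond is nowhere perfectoid over the complement, is false. For a ramified finite map from a smooth proper curve to an elliptic curve, the pullback of the universal cover has perfectoid diamond, also over the ramification points. Theorem B gives the correct condition.
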